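# The exact order of Gaussian approximation for strong Rayleigh vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a random vector in $\mathbb Z_{\ge0}^d$ with a real stable generating polynomial and covariance $\Sigma$. Let $G$ be the Gaussian vector with the same mean and covariance. We show that the squared quadratic Wasserstein distance between $X$ and $G$ is of order $\sum_j\min(1,\Sigma_{jj})$. We also show that, once each atom of $X$ is spread over its unit cube, the total variation distance to $G$ is of order $\min(1,\sqrt{\operatorname{tr}\Sigma^{-1}})$. Both estimates are two-sided, hold for every such $X$, and have absolute constants. They strengthen the central limit theorems of Ghosh–Liggett–Pemantle and Michelen–Sahasrabudhe.

## 1. Introduction

A polynomial is *stable* if it does not vanish when all its variables lie in the open upper half-plane $\mathbb H$. We call a finitely supported random vector $X\in\mathbb Z_{\ge 0}^d$ *stable*, or strong Rayleigh, if $\mathbb E\,z_1^{X_1}\cdots z_d^{X_d}$ is stable. Throughout, $m=\mathbb EX$, $\Sigma=\operatorname{Cov}X$ and $G\sim\mathcal N(m,\Sigma)$.

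### Previous results

Fix $d$. Let $X^{(n)}$ be stable vectors with coordinates at most $M_n$, and suppose $s_n\to\infty$ and $s_n^{-2}\Sigma_n\to A$.

- Ghosh, Liggett and Pemantle [GLP] proved that $(X^{(n)}-m_n)/s_n\Rightarrow\mathcal N(0,A)$ if $s_n/M_n^{1/3}\to\infty$. They asked whether this condition can be removed (Question 1) and what the best quantitative version is (Question 2).
- Michelen and Sahasrabudhe weakened the condition to $s_n>M_n^\varepsilon$ [MS1] and then removed it [MS2].

The theorem of [MS2] is the best multivariate result I know for general stable vectors. It is deduced, by a Cramér–Wold argument, from a sharp univariate Berry–Esseen bound. It gives weak convergence in fixed dimension, on the scale of the largest variance. A quantitative multivariate form is announced in [MS2] but not stated, and I am not aware that it has appeared.

More is known for sums of independent vectors; see [Z, EMZ, B] for Wasserstein bounds. Poisson multinomial laws, which are sums of independent random basis vectors, are stable. For them, total variation approximation by a discretized Gaussian was proved in [VV] and improved in [DDKT, DKS]. The latter bounds have the form $\operatorname{poly}(d)/\operatorname{poly}(\sigma)$, where $\sigma^2$ is the least nontrivial eigenvalue of the covariance. In [DKS] the dependence on $\sigma$ is optimal up to logarithms. General stable polynomials do not factor, so these results do not apply to them.

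### New results

The letters $c,C$ and the symbol $O(\cdot)$ refer to positive absolute constants. Write $W_2(X,Y)^2=\inf\mathbb E|X-Y|^2$, the infimum being over all couplings.

**Theorem A.** For every $d$ and every stable $X\in\mathbb Z^d_{\ge0}$,
$$c\sum_{j=1}^d\min(1,\Sigma_{jj})\le W_2(X,G)^2\le C\sum_{j=1}^d\min(1,\Sigma_{jj}).$$
In particular, $W_2(X,G)\le C\sqrt d$.

**Theorem B.** Let $U$ be uniform on $[-\frac12,\frac12]^d$ and independent of $X$. Put $\tau=\operatorname{tr}\Sigma^{-1}$, with $\tau=\infty$ if $\Sigma$ is singular. For every $d$ and every stable $X\in\mathbb Z^d_{\ge0}$,
$$c\min(1,\sqrt\tau)\le d_{TV}(X+U,G)\le C\min(1,\sqrt\tau).$$

Theorem A assumes nothing about the degree or the covariance. For every $s>0$ it gives
$$W_2\Big(\frac{X-m}{s},\ \mathcal N(0,s^{-2}\Sigma)\Big)\le \frac{C\sqrt d}{s}.$$
This contains the multivariate limit theorems of [GLP, MS1, MS2], including singular limits, and it allows any dimension $d=o(s^2)$. It also answers Question 2 of [GLP] for the metric $W_2$. In fixed dimension, with $s^2=\|\Sigma\|\ge1$, the error has order exactly $1/s$ for every stable law.

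Theorem B is a local limit theorem with a necessary and sufficient condition. Along any sequence of stable vectors, of any dimensions, $d_{TV}(X+U,G)\to0$ if and only if $\operatorname{tr}\Sigma^{-1}\to0$. Rounding gives a discrete form.

**Corollary C.** Let $[G]$ be the lattice point nearest to $G$, and let $\sigma^2>0$ be the least eigenvalue of $\Sigma$. For stable $X$,
$$d_{TV}(X,[G])\le C\sqrt{\operatorname{tr}\Sigma^{-1}}\le C\sqrt d/\sigma .$$
The order $\min(1,\sqrt d/\sigma)$ is attained for every $d$ and arbitrarily large $\sigma$.

Applied with one redundant coordinate deleted, this improves the bounds cited above even for Poisson multinomial laws.

### Method

We reveal one coordinate at a time. Conditioning preserves stability, and Proposition 4 shows that it changes the mean and covariance almost as it would for a Gaussian. The covariance is a graph Laplacian, and the error is controlled by the edges at the revealed vertex. Choosing that vertex adaptively gives the sharp dependence on the dimension.

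Coordinate-exposure martingales for strong Rayleigh measures were used for concentration in [PP]. Tracking a conditional covariance to prove a central limit theorem is in the spirit of [EMZ]. Treating each step as a random perturbation of a Schur complement is analogous to [KS].

**Notation.** For symmetric matrices, $\preceq$ is the positive semidefinite order, $M[b]=b^TMb$, and $M+\lambda$ means $M+\lambda I$. Polarization and scaling show that
$$\pm\Delta\preceq M\quad\Longrightarrow\quad (a^T\Delta b)^2\le M[a]\,M[b].\tag{1}$$
We write $H$ for Shannon entropy, $h$ for differential entropy and $D(\cdot\|\cdot)$ for relative entropy.

## 2. Consequences of stability

We use three standard facts.

**(F1)** The following operations send stable polynomials to stable polynomials or to zero: products, positive scaling of a variable, setting a variable equal to a real number, differentiation, and the inversion $F\mapsto z_j^{\deg_jF}F(\dots,-1/z_j,\dots)$. See [W, Lemma 2.4].

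**(F2)** The homogenization of a stable polynomial with nonnegative coefficients is stable [BBL, Theorem 4.5].

**(F3)** A real rational function with nonnegative imaginary part on $\mathbb H$ has the form $a+bz+\sum_i r_i/(t_i-z)$, with $a,t_i$ real and $b,r_i\ge0$.

By (F1), stable laws are closed under marginals, independent sums, exponential tilts, and conditioning on $X_j=k$.

If $k$ and $k+1$ are possible values of $X_j$, the equal mixture of the two conditional laws is also stable. To see this, write the generating polynomial as $\sum_i z_j^iF_i$. Differentiate $k$ times in $z_j$, invert, differentiate until the degree in $z_j$ is one, and invert again. Up to sign, the result is $aF_k+a'z_jF_{k+1}$ with $a,a'>0$. Now rescale $z_j$, normalize, and multiply by $z_j^k$.

Put $X_0=n-\sum_{l=1}^dX_l$, where $n$ is the total degree, and $m_0=\mathbb EX_0$. By (F2), the generating polynomial $F$ of $(X_0,\dots,X_d)$ is stable. Factoring $F$ in the variable $z_l$ shows that $\varphi_l=\partial_lF/F$ satisfies
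$$\operatorname{Im}\varphi_l\le0\quad\text{on }\mathbb H^{d+1}.\tag{2}$$
For distinct $j,l\in\{0,\dots,d\}$ put $c_{jl}=-\operatorname{Cov}(X_j,X_l)$. Sums over $l\ne j$ always include $l=0$.

Fix $j$ and let $N=X_j$. Its generating polynomial is real-rooted, so $N$ has the law of $n_0+\sum_i\eta_i$, where the $\eta_i$ are independent Bernoulli variables with means $p_i\in(0,1)$. For $k$ in the support of $N$, put
$$q_i=1-p_i,\qquad w_i=p_iq_i,\qquad u_i(k)=\mathbb P\Big(\eta_i=1\,\Big|\,n_0+\sum_{i'}\eta_{i'}=k\Big).$$

**Lemma 1.** For each $l\ne j$ there are $a_{li}\ge0$ such that
$$D_l(k):=m_l-\mathbb E[X_l\mid N=k]=\sum_i a_{li}\,(u_i(k)-p_i),\qquad c_{jl}=\sum_ia_{li}w_i .$$

*Proof.* The function $\psi(z)=\mathbb E[X_lz^N]/\mathbb E[z^N]$ is $\varphi_l$ with $z_j=z$ and all other variables equal to $1$. By (2) and continuity, (F3) applies to $-\psi$. Since $\psi$ is bounded on $(0,\infty)$, it has no pole at $0$ or $\infty$. Its poles therefore lie among the points $-q_i/p_i$, and
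$$\psi(z)=m_l-\sum_ia_{li}\Big(\frac{p_iz}{q_i+p_iz}-p_i\Big),\qquad a_{li}\ge0 .$$
Multiply by $\mathbb E z^N$ and compare coefficients to get the first identity. Taking the covariance with $N$ gives the second. ∎

In particular $c_{jl}\ge0$, as is well known. Set $e_0=0\in\mathbb R^d$. Since $\sum_{l=0}^dX_l$ is constant,
$$\Sigma_{jj}=\sum_{l\ne j}c_{jl},\qquad \Sigma=\sum_{0\le j<l\le d}c_{jl}(e_j-e_l)(e_j-e_l)^T .$$
For $1\le j\le d$ define
$$L_j=\sum_{l\ne j}c_{jl}(e_j-e_l)(e_j-e_l)^T.$$
Then
$$0\preceq L_j\preceq\Sigma,\qquad \sum_{j=1}^dL_j\preceq2\Sigma,\qquad \operatorname{tr}L_j\le2\Sigma_{jj}.\tag{3}$$

**Lemma 2.** For all $b\in\mathbb R^d$ and $1\le j\le d$,
$$\Big|\mathbb E\big[(X_j-m_j)\,(b\cdot(X-m))^2\big]\Big|\le L_j[b].$$

*Proof.* Call the expectation $\kappa$. Work with $(X_0,\dots,X_d)$ and $b\in\mathbb R^{d+1}$. Neither $\kappa$ nor $\sum_{l\neq j}c_{jl}(b_j-b_l)^2$ changes when a constant is added to all the $b_l$, so assume that every $b_l>0$. Let
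$$g(t)=\varphi_j\Big(\frac1{1+tb_0},\dots,\frac1{1+tb_d}\Big).$$
By (2) and conjugation, $\operatorname{Im}g\ge0$ on $\mathbb H$. Also $g$ has no pole in $[0,\infty)$. So (F3) gives $g''(0)=\sum_i2r_i/t_i^3\le0$.

On the other hand,
$$g(t)=(1+tb_j)\,\frac{\mathbb E[X_je^{\omega\cdot X}]}{\mathbb E[e^{\omega\cdot X}]},\qquad \omega_l=-\log(1+tb_l)=-tb_l+\tfrac12t^2b_l^2-\cdots .$$
Expanding to second order,
$$g''(0)=\kappa+\operatorname{Cov}\Big(X_j,\sum_{l=0}^d(b_l^2-2b_jb_l)X_l\Big)=\kappa-\sum_{l\ne j}c_{jl}(b_j-b_l)^2 .$$
This bounds $\kappa$ from above.

The vector $(n-X_l)_{l=0}^d$ also has constant sum. Its generating polynomial $(z_0\cdots z_d)^nF(1/z_0,\dots,1/z_d)$ is stable. It has the same covariances and the opposite third central moments, so the same argument bounds $-\kappa$. ∎

## 3. Sums of Bernoulli variables

Let $N=n_0+\sum_i\eta_i$ have mean $\mu$ and variance $v=\sum_iw_i$. For a real argument $k$, write $y=(k-\mu)/\sqrt v$. We use the standard bound $\mathbb E|N-\mu|^6\le Cv^3$, valid for $v\ge1$.

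**Lemma 3.** If $v$ exceeds an absolute constant, the following hold.

(a) Each $u_i$ is nondecreasing. For $|k-\mu|\le v/4$,
$$u_i(k)-p_i=\frac{w_i}{v}\big(k-\mu+O(1+y^2)\big).$$

(b) For $\delta>0$,
$$\mathbb E\big[|N-\mu|\,|u_i(N)-p_i|\,;\ |N-\mu|>\delta v\big]\le C\delta^{-3}w_i/v .$$

(c) $H(N)\ge\frac12\log(2\pi ev)-C/v$ and $W_2(N,\mathcal N(\mu,v))\le C$.

*Proof.* Let $P$ and $P_i$ be the mass functions of $N$ and $N-\eta_i$. Thus $P(k)=q_iP_i(k)+p_iP_i(k-1)$.

(a) Put $p_i(\theta)=p_ie^\theta/(q_i+p_ie^\theta)$ and $\mu(\theta)=n_0+\sum_ip_i(\theta)$. When $k-1$ and $k$ lie in the support, put $\theta_k=\log(P(k-1)/P(k))$. Log-concavity of $P_i$ gives
$$\frac{P_i(k-2)}{P_i(k-1)}\le\frac{P(k-1)}{P(k)}\le\frac{P_i(k-1)}{P_i(k)},$$
where the last ratio may be infinite. Multiplying by $p_i/q_i$ turns this into a comparison of odds, which says
$$u_i(k-1)\le p_i(\theta_k)\le u_i(k).\tag{4}$$
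This proves monotonicity. Summing over $i$ gives $k-1\le\mu(\theta_k)\le k$, a form of Darroch's theorem [D].

Since $|p_i''|\le p_i'$, we have $w_ie^{-|\theta|}\le p_i'(\theta)\le w_ie^{|\theta|}$. Consequently
$$|\mu(\theta)-\mu|\ge v(1-e^{-|\theta|})\ \text{ for all }\theta,\qquad |p_i(\theta)-p_i-w_i\theta|\le w_i\theta^2\ \text{ for }|\theta|\le1.\tag{5}$$

Suppose $|k-\mu|\le v/4+1$ and $v\ge8$. The support contains every integer within distance $v$ of $\mu$, so $\theta_k$ is defined. Moreover $|\mu(\theta_k)-\mu|\le|k-\mu|+1\le v/2$. The first part of (5) gives $|\theta_k|\le\log2$, and then $|\theta_k|\le2(|k-\mu|+1)/v$. The second part, summed over $i$, gives
$$\theta_k=\frac{k-\mu+O(1+y^2)}{v}.\tag{6}$$
By (4), $p_i(\theta_k)\le u_i(k)\le p_i(\theta_{k+1})$. Now (5) and (6) prove (a).

(b) We have $P(k)(u_i(k)-p_i)=w_i(P_i(k-1)-P_i(k))$. So the expectation is at most
$$w_i(\delta v)^{-3}\sum_k(k-\mu)^4\big(P_i(k-1)+P_i(k)\big)\le C\delta^{-3}w_i/v .$$

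(c) Let $p$ be the density of $N+U_1$, where $U_1$ is independent and uniform on $[-\frac12,\frac12]$. Let $q$ be the density of $\mathcal N(\mu,v)$, and $\ell=\log(p/q)$. Let $J$ be the union of the unit intervals centred at the integers $k$ with $|k-\mu|\le v/4$. Sixth moments give
$$p(J^c)+q(J^c)+\int_{J^c}p\log(1/q)\le C/v.\tag{7}$$

By (6), $\ell(k)-\ell(k-1)=O((1+y^2)/v)$ for consecutive integers in $J$. On the unit interval around $k$, $\ell$ varies by $O((1+|k-\mu|)/v)$. Hence, with $a=\ell(\lfloor\mu\rfloor)$,
$$\ell=a+O\big((1+|y|^3)/\sqrt v\big)\quad\text{on }J.$$
Integrate the inequalities $q\ell\le p-q\le p\ell$ over $J$ and use (7). This gives $|a|\le C/\sqrt v$.

On $J$, Taylor's theorem gives $p\ell-p+q\le\frac12\ell^2\max(p,q)$. Off $J$ we use $p\le1$ and (7). Therefore
$$D(p\|q)=\int(p\ell-p+q)\le C/v .$$
Since $D(p\|q)=\frac12\log(2\pi ev)+\frac1{24v}-H(N)$, the entropy bound follows. Talagrand's inequality [T] states that $W_2(p,q)^2\le2vD(p\|q)$. With $|U_1|\le\frac12$, this gives the Wasserstein bound. ∎

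## 4. Revealing one coordinate

Let $X$ be stable and fix $j\in\{1,\dots,d\}$ with $\Sigma_{jj}>0$. Put $N=X_j$, $\mu=m_j$, $v=\Sigma_{jj}$, and
$$x=\Sigma e_j/\sqrt v,\qquad S=\Sigma-xx^T,\qquad Q=L_j/v .$$
Given $G_j=k$, the Gaussian $G$ has mean $m+x(k-\mu)/\sqrt v$ and covariance $S$. We measure the deviation of $X$ from this behaviour by
$$r_k=\mathbb E[X\mid N=k]-m-x\,\frac{k-\mu}{\sqrt v},\qquad \Gamma_k=\operatorname{Cov}(X\mid N=k),\qquad\Delta_k=\Gamma_k-S .$$
The matrices $S,\Gamma_k,\Delta_k$ have zero $j$-th row and column.

**Proposition 4.** There is an absolute integer $v_0\ge1$ such that, if $v\ge v_0$,
$$-\mathbb E\Delta_N=\mathbb E\,r_Nr_N^T\preceq CQ,\qquad \mathbb E\big[\Delta_N(\Gamma_N+I)^{-1}\Delta_N\big]\preceq CQ .$$

*Proof.* For $l\ne j$ put $f_l=e_j-e_l$ and $\alpha_l=c_{jl}/v$. Then
$$\sum_l\alpha_l=1,\qquad Q=\sum_l\alpha_lf_lf_l^T,\qquad x/\sqrt v=\sum_l\alpha_lf_l.$$
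We have $\sum_lD_l(k)=k-\mu$. By Lemmas 1 and 3(a), each $D_l$ is nondecreasing, and
$$D_l(k)=\alpha_l\big(k-\mu+O(1+y^2)\big)\qquad\text{for }|k-\mu|\le v/4.\tag{8}$$

*Step 1: a majorant.* Put
$$s_k=1+|k-\mu|,\qquad\rho_l(k)=|D_l(k)|+\alpha_ls_k,\qquad K_k=\sum_l\rho_l(k)f_lf_l^T .$$
Let $k_0=\lfloor\mu\rfloor$. By (8), $|D_l(k_0)|\le C\alpha_l$. The numbers $D_l(k)-D_l(k_0)$ have a common sign and sum to $k-k_0$. So for all $k$ in the support,
$$\sum_l\rho_l(k)\le Cs_k,\qquad \operatorname{tr}K_k\le Cs_k.\tag{9}$$
If $|k-\mu|\le v/4$, then $y^2\le s_k$, and (8) gives
$$K_k\preceq Cs_kQ.\tag{10}$$
If $0<\delta\le1/4$ and $\delta v\ge1$, then Lemma 1, Lemma 3(b) and the fourth moment bound give
$$\mathbb E\big[s_NK_N\,;\ |N-\mu|>\delta v\big]\preceq C\delta^{-3}Q.\tag{11}$$

*Step 2: the mean.* We have $r_k=\sum_l(D_l(k)-\alpha_l(k-\mu))f_l$. By Cauchy–Schwarz and (8),
$$r_kr_k^T\preceq C(1+y^2)^2Q\qquad\text{for }|k-\mu|\le v/4.$$
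By Cauchy–Schwarz and (9), $r_kr_k^T\preceq Cs_kK_k$ for every $k$. Using (11) with $\delta=1/4$, we get $\mathbb Er_Nr_N^T\preceq CQ$.

The vector $r_N$ is centred and uncorrelated with $N$. So the law of total covariance reads $\Sigma=\mathbb E\Gamma_N+xx^T+\mathbb Er_Nr_N^T$. This proves the first assertion.

*Step 3: the covariance.* Apply Lemma 2 to the equal mixture of the laws given $N=k$ and $N=k+1$. For this mixture, the third moment in Lemma 2 is $\frac14(\Gamma_{k+1}-\Gamma_k)[b]$, and the weight $c_{jl}$ is $\frac14(D_l(k+1)-D_l(k))$. Hence
$$\pm(\Gamma_{k+1}-\Gamma_k)\preceq\sum_l\big(D_l(k+1)-D_l(k)\big)f_lf_l^T .$$
Telescoping gives $\pm(\Gamma_k-\Gamma_{k_0})\preceq CK_k$. By (10) and (11), $\mathbb EK_N\preceq C\sqrt v\,Q$. Since $S-\Gamma_{k_0}=\mathbb E(\Gamma_N-\Gamma_{k_0})+\mathbb Er_Nr_N^T$, it follows that
$$\pm\Delta_k\preceq C(K_k+\sqrt v\,Q).\tag{12}$$
In particular, for $|k-\mu|\le v/4$,
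$$\pm\Delta_k\preceq \gamma_kQ,\qquad \gamma_k=C_1(\sqrt v+|k-\mu|),\tag{13}$$
with $C_1\ge1$ absolute. Fix $\delta=1/(4C_1)$ and enlarge $v_0$ so that $v_0\ge\delta^{-2}$.

*Step 4: the quadratic term.* Suppose first that $|k-\mu|\le\delta v$, so that $\gamma_k\le v/2$. By (3), $Q\preceq\Sigma/v$. So (13) and (1) give
$$|\Delta_k[a]|\le\tfrac12\Sigma[a],\qquad (a^T\Delta_kb)^2\le\frac{\gamma_k^2}{v}\,\Sigma[a]\,Q[b].$$
The left sides do not depend on $a_j$, and $\min_{a_j}\Sigma[a]=S[a]$. We may therefore replace $\Sigma[a]$ by $S[a]$ in both inequalities. The first then gives $S\preceq2\Gamma_k$, and the second gives
$$b^T\Delta_k(\Gamma_k+I)^{-1}\Delta_kb=\sup_{a\ne0}\frac{(a^T\Delta_kb)^2}{(\Gamma_k+I)[a]}\le\frac{2\gamma_k^2}{v}\,Q[b].$$
Since $\mathbb E\gamma_N^2\le Cv$, these values of $k$ contribute at most $CQ$.

Now suppose that $|k-\mu|>\delta v$. Then $s_k\ge\sqrt v$, so (12) gives $\pm\Delta_k\preceq CK_k$. By (1) and (9),
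$$(a^T\Delta_kb)^2\le Cs_k|a|^2K_k[b].$$
Thus $\Delta_k(\Gamma_k+I)^{-1}\Delta_k\preceq Cs_kK_k$, and (11) completes the proof. ∎

## 5. Proof of Theorem A

Call a vector *padded* if it has the law of $X'+\xi$, where $X'$ is stable and $\xi$ is independent of $X'$ with i.i.d. $\operatorname{Bin}(4v_0,\frac12)$ coordinates. A padded vector is stable, and its covariance is at least $v_0I$. Given its $j$-th coordinate, the remaining coordinates are again padded, because $X'+\xi_je_j$ is stable and independent of the other $\xi_l$.

Write $\beta(\Sigma,B)=W_2(\mathcal N(0,\Sigma),\mathcal N(0,B))^2$. For $\Sigma\succ0$ and $B\succeq0$, put
$$\Theta=\Sigma^{-1/2}(\Sigma^{1/2}B\Sigma^{1/2})^{1/2}\Sigma^{-1/2}\succeq0.$$
Then $\Theta\Sigma\Theta=B$, and the classical formula for $W_2$ between Gaussians [GS] reads
$$\beta(\Sigma,B)=\operatorname{tr}\big((I-\Theta)\Sigma(I-\Theta)\big).$$

**Proposition 5.** There is an absolute $C_2$ with the following property. Fix $d\ge1$ and put $A_n=4(1+C_2/d)^n$. For every padded $X$ of dimension $n\le d$ and every $n\times n$ matrix $B\succeq0$,
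$$W_2(X-m,\mathcal N(0,B))^2\le A_n\big(\beta(\Sigma,B)+d\big).$$

*Proof.* We use induction on $n$, the case $n=0$ being trivial. Write $\beta=\beta(\Sigma,B)$.

If $\operatorname{tr}\Sigma\le d$, an independent coupling gives $W_2(X-m,\mathcal N(0,\Sigma))^2\le2d$. The triangle inequality then gives the bound $4d+2\beta$, which suffices. So assume $\operatorname{tr}\Sigma>d$.

*Choice of coordinate.* By (3) and Cauchy–Schwarz,
$$\sum_j\operatorname{tr}(\Theta L_j)\le2\operatorname{tr}(\Theta\Sigma)\le2\operatorname{tr}\Sigma+2\sqrt{\beta\operatorname{tr}\Sigma}.$$
Since $\sum_j\Sigma_{jj}=\operatorname{tr}\Sigma$, some $j$ satisfies, in the notation of Section 4,
$$\operatorname{tr}(\Theta Q)\le2+2\sqrt{\beta/d}\le3(1+\beta/d).\tag{14}$$
Put $B'=\Theta S\Theta$, so that $B=B'+(\Theta x)(\Theta x)^T$.

*The remaining Gaussian cost.* On $e_j^\perp$ we have $S\succ0$ and $\Gamma_k\succeq I$. In this paragraph, inverses and square roots are taken on that subspace. Let $Z$ be a standard Gaussian on $e_j^\perp$, and let $M=S^{-1/2}\Delta_kS^{-1/2}$. The vectors
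$$S^{1/2}(I+M)^{1/2}Z\qquad\text{and}\qquad\Theta S^{1/2}Z$$
have covariances $\Gamma_k$ and $B'$. The scalar inequality $2\sqrt{1+t}\ge2+t-t^2/(1+t)$, valid for $t>-1$, gives
$$2S^{1/2}(I+M)^{1/2}S^{1/2}\succeq2S+\Delta_k-\Delta_k\Gamma_k^{-1}\Delta_k .$$
Since $\Theta\succeq0$, this coupling yields
$$\beta(\Gamma_k,B')\le\operatorname{tr}\big((I-\Theta)S(I-\Theta)\big)+\operatorname{tr}\Delta_k+\operatorname{tr}\big(\Theta(-\Delta_k+\Delta_k\Gamma_k^{-1}\Delta_k)\big).$$
The first term equals $\beta-|x-\Theta x|^2$. Also $\mathbb E\operatorname{tr}\Delta_N\le0$ and $\Gamma_k^{-1}\preceq2(\Gamma_k+I)^{-1}$. Proposition 4 and (14) therefore give
$$\mathbb E\,\beta(\Gamma_N,B')\le\beta-|x-\Theta x|^2+C(1+\beta/d).\tag{15}$$

*The induction hypothesis.* Let $\Pi$ be the orthogonal projection onto $e_j^\perp$. For any law $\nu$ on $e_j^\perp$,
$$W_2(\nu,\mathcal N(0,B'))^2=W_2(\nu,\mathcal N(0,\Pi B'\Pi))^2+B'_{jj}.$$
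Let $\nu_k$ be the centred law of $X$ given $N=k$. Apply the identity to $\nu_k$ and to $\mathcal N(0,\Gamma_k)$. Since $A_{n-1}\ge1$, the induction hypothesis gives
$$W_2(\nu_k,\mathcal N(0,B'))^2\le A_{n-1}\big(\beta(\Gamma_k,B')+d\big).\tag{16}$$

*The coupling.* By Lemma 3(c), couple $N$ with $\zeta\sim\mathcal N(0,1)$ so that $\mathbb E(N-\mu-\sqrt v\,\zeta)^2\le C$. We have $|x|^2/v\le2$ and $\mathbb E|r_N|^2\le C\operatorname{tr}Q\le C$. Hence
$$\mathbb E\big|\mathbb E[X\mid N]-m-\Theta x\,\zeta\big|^2\le2|x-\Theta x|^2+C.\tag{17}$$

Given $(N,\zeta)$, couple $X-\mathbb E[X\mid N]\sim\nu_N$ optimally with $G'\sim\mathcal N(0,B')$. Then $G'$ is independent of $\zeta$, so $\Theta x\,\zeta+G'\sim\mathcal N(0,B)$. The difference $X-\mathbb E[X\mid N]-G'$ is centred given $(N,\zeta)$, so the two squared costs add. By (15)–(17) and $A_{n-1}\ge2$, the total cost is at most
$$2|x-\Theta x|^2+C+A_{n-1}\big(\beta-|x-\Theta x|^2+C(1+\beta/d)+d\big)\le A_{n-1}(1+C_2/d)(\beta+d),$$
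for an absolute $C_2$. ∎

**Upper bound.** Taking $n=d$ and $B=\Sigma$ gives $W_2(X,G)^2\le4e^{C_2}d$ for padded $X$.

For a general stable $X$, apply this to $X+\xi$. After centring, adding $\xi$ moves both $X$ and its matching Gaussian by at most $\sqrt{v_0d}$ in $W_2$. So $W_2(X,G)^2\le Cd$ for every stable $X$.

Finally, apply this bound to the marginal on $\{j:\Sigma_{jj}\ge1\}$, and extend the coupling to the full vectors. Each remaining coordinate costs at most $4\Sigma_{jj}$.

**Lower bound.** This is the usual lattice obstruction, as in [Z]. Let $\sigma_j^2=\Sigma_{jj}>0$. The sum of a unimodal density over a translate of $\mathbb Z$ is at most one plus its maximum. Hence
$$\mathbb P(\operatorname{dist}(G_j,\mathbb Z)\le\varepsilon)\le2\varepsilon(1+1/\sigma_j).$$
For $\varepsilon=\min(1,\sigma_j)/8$ the right side is at most $\frac12$. So every coupling has $\mathbb E(X_j-G_j)^2\ge\min(1,\Sigma_{jj})/128$. Sum over $j$. ∎

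## 6. The upper bound in Theorem B

We show that $X+U$ is close to a vector whose entropy is nearly maximal for its covariance. For a constant $\lambda$ chosen below, put $t(\Sigma)=\operatorname{tr}(\Sigma+\lambda)^{-1}$.

**Proposition 6.** There are absolute constants $\lambda\ge v_0$ and $A$ with the following property. For every stable $X$ there is a random vector $Y$ with a bounded density such that $\mathbb EY=m$, $\operatorname{Cov}Y\preceq\Sigma+\lambda$, and
$$d_{TV}(Y,X+U)\le2\lambda\,t(\Sigma),\qquad h(Y)\ge\tfrac12\log\det\big(2\pi e(\Sigma+\lambda)\big)-A\,t(\Sigma).$$

*Proof.* We use induction on $d$. For $d=0$, traces, entropies and log-determinants are zero, and there is nothing to prove. If $t(\Sigma)\ge1/(2\lambda)$, take $Y\sim\mathcal N(m,\Sigma+\lambda)$.

Otherwise $\Sigma\succ\lambda I$. By (3), $\sum_j\operatorname{tr}(\Sigma^{-1}L_j)\le2d$. Choose $j$ with
$$\operatorname{tr}(\Sigma^{-1}L_j)\le2,\tag{18}$$
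and use the notation of Section 4. Then $v\ge\lambda\ge v_0$. We regard $S,\Gamma_k,\Delta_k$ as $(d-1)\times(d-1)$ matrices, extended by zeros when compared with $d\times d$ matrices.

*Step 1: the Schur complement.* Let $R=(\Sigma+\lambda)^{-1}$ and $g=R_{jj}$. Then
$$\frac1{2v}\le\frac1{v+\lambda}\le g\le\frac1{2\lambda},\qquad 1-x^TRx=\frac{\lambda(\Sigma R)_{jj}}v=\frac{\lambda(1-\lambda g)}v .$$
The matrix $\Sigma+\lambda-xx^T$ is block diagonal, with blocks $S+\lambda$ and $\lambda$. The rank-one update formulas for the determinant and the inverse give
$$\det(\Sigma+\lambda)=\frac{v}{1-\lambda g}\,\det(S+\lambda),\tag{19}$$
$$t(\Sigma)-t(S)=\frac1\lambda-\frac{x^TR^2x}{1-x^TRx}=\frac{(\Sigma R^2)_{jj}}{(\Sigma R)_{jj}}\ge\frac g2.\tag{20}$$
The last inequality holds because $\Sigma$ commutes with $R$ and $\frac12I\preceq\Sigma R\preceq I$.

*Step 2: fluctuations.* Put
$$T=(S+\lambda)^{-1},\qquad V=\mathbb E\big[-\Delta_N+\Delta_N(\Gamma_N+\lambda)^{-1}\Delta_N\big].$$
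Two applications of the resolvent identity give
$$\mathbb E(\Gamma_N+\lambda)^{-1}=T+TVT.\tag{21}$$
By Proposition 4, $0\preceq V\preceq CQ$. We have $T\preceq S^{-1}$, and $S^{-1}$ is $\Sigma^{-1}$ with row and column $j$ deleted. So (18) gives
$$\operatorname{tr}(TV)\le\operatorname{tr}(\Sigma^{-1}V)\le C/v\le C_3\,g,$$
where $C_3$ does not depend on $\lambda$.

Fix $\lambda=\max(v_0,4C_3)$. Since $T^2\preceq T/\lambda$, equations (20) and (21) give
$$\mathbb E\,t(\Gamma_N)\le t(\Sigma)-g/4.\tag{22}$$
Next use $\log\det M\le\operatorname{tr}(M-I)$ with $M=T^{-1/2}(\Gamma_N+\lambda)^{-1}T^{-1/2}$. By (21),
$$\mathbb E\log\det(\Gamma_N+\lambda)\ge\log\det(S+\lambda)-C_3\,g.\tag{23}$$

*Step 3: construction.* Let $Y^{(k)}$ be given by the induction hypothesis for the law of $(X_l)_{1\le l\le d,\ l\ne j}$ given $N=k$. Set $Y_j=N+U_j$. Given $N=k$, let the other coordinates of $Y$ have the law of $Y^{(k)}$, independently of $U_j$.

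Given $N=k$, the vector $Y$ has mean $\mathbb E[X\mid N=k]$ and covariance at most $\Gamma_k+\lambda I_d$. Hence $\mathbb EY=m$ and $\operatorname{Cov}Y\preceq\Sigma+\lambda$. By (22),
$$d_{TV}(Y,X+U)\le2\lambda\,\mathbb Et(\Gamma_N)\le2\lambda\,t(\Sigma).$$
Finally, $h(Y)=H(N)+\sum_k\mathbb P(N=k)\,h(Y^{(k)})$. Combining Lemma 3(c), the induction hypothesis, (19), (22) and (23),
$$h(Y)\ge\tfrac12\log\det\big(2\pi e(\Sigma+\lambda)\big)-A\,t(\Sigma)+\Big[\frac{Ag}4-\frac Cv-\frac{C_3g}2+\frac12\log(1-\lambda g)\Big].$$
We have $1/v\le2g$ and $\frac12\log(1-\lambda g)\ge-\lambda g$. So the bracket is nonnegative when $A$ is a large enough absolute constant. ∎

Now suppose $\Sigma$ is nonsingular, and take $Y$ from Proposition 6. Since $t(\Sigma)\le\tau$,
$$D(Y\|G)=-h(Y)+\tfrac12\log\det(2\pi\Sigma)+\tfrac12\operatorname{tr}(\Sigma^{-1}\operatorname{Cov}Y)\le(A+\lambda/2)\,\tau .$$
Pinsker's inequality gives $d_{TV}(X+U,G)\le2\lambda\tau+C\sqrt\tau$. Since also $d_{TV}\le1$, the upper bound follows. ∎

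## 7. The lower bound in Theorem B, and Corollary C

Put $\varepsilon=d_{TV}(X+U,G)$. If $\Sigma$ is singular, then $\varepsilon=1$. Otherwise let $\tau_j=(\Sigma^{-1})_{jj}$.

Suppose some $\tau_j\ge1$. The frequency $2\pi\Sigma^{-1}e_j/\tau_j$ has $j$-th coordinate $2\pi$, so the characteristic function of $X+U$ vanishes there. That of $G$ has modulus $e^{-2\pi^2/\tau_j}$ there. Hence $\varepsilon\ge\frac12e^{-2\pi^2}$. We may therefore assume that all $\tau_j<1$.

*A fourth moment bound.* Let $a=\Sigma^{-1}e_j/\sqrt{\tau_j}$. Then $\operatorname{Var}(a\cdot X)=1$ and $|a_l|\le\sqrt{\tau_l}\le1$ for all $l$. Put $\Lambda(s)=\log\mathbb Ee^{s\,a\cdot(X-m)}$. Lemma 2 and (3), applied to the tilted laws, give $|\Lambda'''|\le2\Lambda''$. Hence $\Lambda(\pm1)\le e^2/2$, and so $\mathbb E(a\cdot(X-m))^4\le C$. Summing over $j$ by Minkowski's inequality,
$$\mathbb E|\Sigma^{-1}(X-m)|^4\le C\tau^2 .$$

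*Reflection in the unit cubes.* For $k\in\mathbb Z^d$ and $u\in(-\frac12,\frac12)^d$, define
$$\Phi(k+u)=u^T\Sigma^{-1}(k-m).$$
Then $\mathbb E\Phi(X+U)^2=\tau/12$ and $\mathbb E\Phi(X+U)^4\le C\tau^2$. By the Paley–Zygmund inequality,
$$\mathbb E|\tanh\Phi(X+U)|\ge c\min(1,\sqrt\tau).\tag{24}$$

The density $q$ of $G$ satisfies $q(k+u)/q(k-u)=e^{-2\Phi(k+u)}$. Pairing $u$ with $-u$ gives
$$\mathbb E\operatorname{sgn}\Phi(G)=-\mathbb E|\tanh\Phi(G)|,\qquad \mathbb E\operatorname{sgn}\Phi(X+U)=0 .$$
Thus $\mathbb E|\tanh\Phi(G)|\le2\varepsilon$, and so $\mathbb E|\tanh\Phi(X+U)|\le3\varepsilon$. Together with (24), this completes the proof of Theorem B. ∎

**Proof of Corollary C.** The upper bound follows from Theorem B, because $[X+U]=X$ almost surely.

For sharpness, let the $X_j$ be independent $\operatorname{Bin}(3n,\frac13)$ variables, so that $\sigma^2=2n/3$. By symmetry, $\mathbb E\sin(([G_1]-n)/\sigma)=0$. The third cumulant of $X_1$ is $\sigma^2/3$, so expanding its characteristic function gives
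$$\mathbb E\sin\frac{X_1-n}{\sigma}=-\frac{e^{-1/2}}{18\,\sigma}+O(\sigma^{-2}).$$
Hence $d_{TV}(X_1,[G_1])\ge c/\sigma$ for large $n$. By Kontorovich's inequality [K, Theorem 1], two product measures whose marginals are at distances $\delta_1,\dots,\delta_d$ are at total variation distance at least $c\min(1,(\sum_j\delta_j^2)^{1/2})$. This gives $d_{TV}(X,[G])\ge c\min(1,\sqrt d/\sigma)$. ∎
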